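\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{propsec}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb C_+}
\newcommand{\B}{\mathcal B}
\newcommand{\z}{\mathsf z}
\newcommand{\udim}{\overline{\dim}_B}
\newcommand{\ldim}{\underline{\dim}_B}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On the Dimension of the Spectrum of Weakly Coupled\\ Sturmian Hamiltonians of Arbitrary Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

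\begin{abstract}
We determine the Hausdorff and box-counting dimensions of the spectrum of a Sturmian Hamiltonian to first order in the coupling $\lambda$, for every irrational frequency. The dimensions tend to one uniformly in the frequency. For frequencies of bounded type, and for almost every frequency, they equal $1-\frac{2}{\pi^2}\lambda+o(\lambda)$. We also find, at every coupling, the frequencies for which the Hausdorff dimension equals one. The proofs rest on an exact identity for the Lyapunov exponent in the gaps and on potential theory in a comb domain.
\end{abstract}

\tableofcontents

\section{Introduction}

For $\lambda>0$, an irrational $\alpha\in(0,1)$ and $\omega\in\R/\Z$, the Sturmian Hamiltonian acts on $\ell^2(\Z)$ by
$$[H_{\lambda,\alpha,\omega}u](n)=u(n+1)+u(n-1)+\lambda\chi_{[1-\alpha,1)}(\omega+n\alpha \bmod 1)\,u(n).$$
Its spectrum $\sigma_{\lambda,\alpha}$ does not depend on $\omega$ and is a Cantor set of measure zero \cite{BIST}. We refer to \cite{DF} for the general theory.

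Luna \cite{Lu} proved that $\dim_H\sigma_{\lambda,\alpha}\to1$ as $\lambda\to0$ when $\alpha$ is of bounded type, and expected the same for every irrational $\alpha$. We prove this, uniformly in $\alpha$, and we find the exact rate. Write $\alpha=[a_1,a_2,\dots]$, with convergents $p_n/q_n$ and $q_0=1$. For $\lambda\le\frac12$ put
$$\ell_k=\log\min\left\{\frac{q_k}{q_{k-1}},\frac1\lambda\right\},\qquad S_n=\ell_1+\dots+\ell_n,$$
$$\overline\kappa_\lambda(\alpha)=\limsup_{n\to\infty}\frac{S_n}{\log q_n},\qquad \underline\kappa_\lambda(\alpha)=\liminf_{n\to\infty}\frac{S_n}{\log q_n}.$$
Both numbers lie in $[0,1]$. Finally, let $\varepsilon_\lambda=\log\log(1/\lambda)/\log(1/\lambda)$.

\begin{theorem}\label{main}
There is a $\lambda_0>0$ such that for all $\lambda\in(0,\lambda_0)$ and all irrational $\alpha\in(0,1)$,
\begin{align*}
1-\dim_H\sigma_{\lambda,\alpha}&=\left(\frac2{\pi^2}+O(\varepsilon_\lambda)\right)\lambda\,\overline\kappa_\lambda(\alpha),\\
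1-\udim\sigma_{\lambda,\alpha}&=\left(\frac2{\pi^2}+O(\varepsilon_\lambda)\right)\lambda\,\underline\kappa_\lambda(\alpha).
\end{align*}
The implied constants are absolute. The first formula also holds with $\ldim$ in place of $\dim_H$.
\end{theorem}

\begin{corollary}\label{cor}
As $\lambda\to0$, the following hold.
\begin{itemize}
\item[(1)] $\inf_\alpha\dim_H\sigma_{\lambda,\alpha}=1-\frac2{\pi^2}\lambda+o(\lambda)$, the infimum being over all irrationals.
\item[(2)] For every $\alpha$ of bounded type, and for Lebesgue almost every $\alpha$, the Hausdorff and box-counting dimensions of $\sigma_{\lambda,\alpha}$ are $1-\frac2{\pi^2}\lambda+o(\lambda)$.
\item[(3)] For every irrational $\alpha$, the ratio $(1-\dim_H\sigma_{\lambda,\alpha})/\lambda$ converges to $\frac2{\pi^2}\sup_{\lambda}\overline\kappa_\lambda(\alpha)$.
\end{itemize}
\end{corollary}

For the Fibonacci Hamiltonian, $\alpha=\frac{\sqrt5-1}2$, Damanik and Gorodetski \cite{DG} showed that $1-\dim_H\sigma_{\lambda,\alpha}$ lies between two constant multiples of $\lambda$. Convergence of the dimension to one was extended to eventually periodic continued fractions by Mei \cite{M}, and to bounded type in \cite{Lu}. These proofs estimate the thickness of a Cantor set through hyperbolicity of trace maps. As far as we know, the constant $2/\pi^2$ had not been established for any frequency. In the physics literature, weakly modulated quasiperiodic chains were studied by formal perturbation theory in \cite{SM,RS}. In particular, R\"udinger and Sire \cite{RS} computed first-order corrections to the dimensions and predicted that they do not depend on the frequency. Theorem \ref{main} shows for which frequencies this is so.

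The method also applies when the coupling is not small.

\begin{theorem}\label{allcoupling}
For every $\lambda>0$ and every irrational $\alpha\in(0,1)$ we have $\dim_H\sigma_{\lambda,\alpha}>0$. Moreover,
\begin{align*}
\dim_H\sigma_{\lambda,\alpha}=1&\iff\liminf_{n\to\infty}(a_1\cdots a_n)^{1/n}=\infty,\\
\udim\sigma_{\lambda,\alpha}=1&\iff\limsup_{n\to\infty}(a_1\cdots a_n)^{1/n}=\infty.
\end{align*}
\end{theorem}

The statements on Hausdorff dimension are due to Liu and Wen \cite{LW} for $\lambda>20$. The statement on box dimension is due to Liu, Qu and Wen \cite{LQW} for $\lambda\ge24$. See \cite{CQ} for finer results in that regime and for the obstacles to carrying those methods to small $\lambda$. At arbitrary coupling, positivity was known when the averages of the $a_k$ are bounded \cite{DKL}, and $\dim_H\sigma_{\lambda,\alpha}<1$ was known for eventually periodic expansions \cite{Ca,M}.

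\subsection{Background Material}

Let $N$ be the integrated density of states and $L$ the Lyapunov exponent. The function $N$ is continuous, $dN$ has support $\sigma_{\lambda,\alpha}$, and the Thouless formula $L(z)=\int\log|z-E|\,dN(E)$ holds \cite{DF}. By \cite{BIST}, $L$ vanishes on $\sigma_{\lambda,\alpha}$. Thus $L$ is continuous on $\mathbb C$, positive off the spectrum, and concave on each gap. By the gap labelling theorem \cite{BBG}, on each gap $N$ equals the fractional part $\{m\alpha\}$ for a unique integer $m\ne0$, the \emph{label} of the gap. We define the \emph{height}
$$h_m(\lambda)=\max\{L(E):E\in\R,\ N(E)=\{m\alpha\}\}.$$

Replacing $\alpha$ by $p_n/q_n$, with $\omega=0$, gives a periodic operator. Denote its integrated density of states and Lyapunov exponent by $N_n$ and $L_n$. We use two standard facts.
\begin{itemize}
\item[(P1)] $dN_n\to dN$ weakly. Hence $N_n\to N$ uniformly, and $\limsup L_n(E_n)\le L(E)$ whenever $E_n\to E$.
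\item[(P2)] Each $E\notin\sigma_{\lambda,\alpha}$ has a neighborhood that misses the periodic spectra for all large $n$ \cite{BIST}. Hence $L_n(E)\to L(E)$.
\end{itemize}

\subsection{Approach and Outline of Paper}

We do not use hyperbolic dynamics. The main step is the following estimate of the heights.

\begin{theorem}\label{heights}
There are absolute constants $\eta_0,C_0>0$ such that the following hold for all irrational $\alpha$, all $\lambda>0$ and all $m\neq0$.
\begin{itemize}
\item[(1)] $h_m(\lambda)\le\dfrac{\lambda}{2|m|}$.
\item[(2)] Suppose that $0<\eta\le\eta_0$ and that some $k$ satisfies
\begin{equation}\label{regular}
|m|/\eta\le q_k\le\eta|m|/\lambda.
\end{equation}
Then, for every $\lambda'\ge\lambda$,
$$h_m(\lambda)\le(1+C_0\eta)\frac{\lambda}{2\pi|m|}\qquad\text{and}\qquad h_m(\lambda')\ge(1-C_0\eta)\frac{\lambda}{2\pi|m|}.$$
\end{itemize}
\end{theorem}

Given $m$ and $\lambda'$, condition (\ref{regular}) holds for a large $k$ and a small $\lambda\le\lambda'$. So part (2) is a quantitative form of the theorem of Band, Beckus and Loewy \cite{BBL} that all gaps are open. We do not use that theorem.

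The function $N+iL/\pi$ extends to a conformal map of the upper half-plane onto a comb domain, whose slits stand at the points $\{m\alpha\}$ and have heights $h_m/\pi$. Heuristically, a slit of height $h$ removes a proportion $2h$ of the base. The labels $\pm m$ then remove a proportion $\frac{2\lambda}{\pi^2m}$, which explains the constant in Theorem \ref{main}. We make this rigorous with explicit harmonic barriers.

\begin{itemize}
\item Section \ref{sec:heights} expresses the label of a periodic gap as the rotation number of an explicit matrix product, and deduces Theorem \ref{heights}.
\item Section \ref{sec:tools} introduces the comb and the functions from which the barriers are built.
\item Section \ref{sec:main} contains the dimension estimates.
\item Section \ref{sec:end} completes the proofs of Theorems \ref{main} and \ref{allcoupling} and Corollary \ref{cor}.
\end{itemize}
Unless stated otherwise, $C$ and the constants in $O(\cdot)$ are absolute. Constants $C_*$ may depend on the frequency and the coupling. We write $\|\cdot\|$ for the distance to $\Z$.

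\section{Gap Labels as Rotation Numbers}\label{sec:heights}

\subsection{A Product Formula for Rational Frequencies}

The universal cover $\widetilde G$ of $SL(2,\R)$ acts on the angle $\varphi\in\R$ of a vector by increasing homeomorphisms. They commute with the central element $\z:\varphi\mapsto\varphi+\pi$, which covers $-I$. The number $\rot(g)=\lim g^n(\varphi)/(n\pi)$ is invariant under conjugation and monotone for the pointwise order, and $\rot(g\z^i)=\rot(g)+i$.

A matrix $Y=\left(\begin{smallmatrix}x&-b\\c&y\end{smallmatrix}\right)\in SL(2,\R)$ with $x,y\ge0$ and $b,c>0$ will always be lifted so that
\begin{equation}\label{lift}
\frac{i\pi}2<Y\left(\frac{i\pi}2\right)\le\frac{(i+1)\pi}2\qquad(i\in\Z).
\end{equation}
The second inequality is strict if $x,y>0$.

Fix coprime integers $0<p<q$. Given $\lambda,L>0$, define $q$-periodic sequences
\begin{equation}\label{bc}
b_j=\lambda\sum_{\substack{r\ge0\\(r+1)p\equiv j}}e^{-(2r+1)L},\qquad c_j=\lambda\sum_{\substack{r\ge0\\-rp\equiv j}}e^{-(2r+1)L},
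\end{equation}
with congruences modulo $q$. Summing geometric series gives
$$\sum_{j=0}^{q-1}b_j=\sum_{j=0}^{q-1}c_j=\Lambda:=\frac\lambda{2\sinh L},\qquad b_jc_j=\frac{\lambda^2}{4\sinh^2(qL)}.$$
Call $(x,y)$ \emph{admissible} if $x,y\ge0$ and $xy=1-b_jc_j$. For such a pair, set
$$Y_j=\begin{pmatrix}x&-b_j\\c_j&y\end{pmatrix},\qquad\rho(x,y)=\rot(Y_{q-1}\cdots Y_0).$$
By (\ref{lift}), $0\le\rho(x,y)\le q/2$.

In the next lemma, $N$ and $L$ refer to the periodic operator with frequency $p/q$ and coupling $\lambda$.

\begin{lemma}\label{product}
Let $0<|m|\le q/2$. There is an open gap $G$ on which $N\equiv mp/q\pmod1$. If $E\in G$ and $L=L(E)$ satisfies $2\sinh(qL)\ge\lambda$, then $\rho(x,y)=|m|$ for some admissible pair $(x,y)$. There is an $E\in G$ at which this holds with $x=y$.
\end{lemma}

\begin{proof}
Let $A=\left(\begin{smallmatrix}E&-1\\1&0\end{smallmatrix}\right)$ and $P=\left(\begin{smallmatrix}1&0\\\lambda&1\end{smallmatrix}\right)$, so that the one-step transfer matrices are $A$ and $AP$. The commutator of $A$ and $P$ has trace $2+\lambda^2$; this is the Fricke--Vogt invariant. Lift $P$ so that it has fixed points, and lift $A$ continuously in $E$ so that it has fixed points for $E>2$. By Sturm oscillation theory, the lifted monodromy $M$ satisfies $\rot M=q(1-N(E))$.

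\medskip\noindent\textbf{Step 1: Frames.} Put $e_j=\lfloor(j+p)/q\rfloor$ and $C_j=P^{-e_j}AP^{e_j}$. Then
$$C_{j+q}=P^{-1}C_jP,\qquad C_{(q-1)p}\cdots C_pC_0=P^{-p}M.$$
Take any $E$ with $|\tr M|>2$ and an integer $m$ with $N(E)\equiv mp/q\pmod 1$. Then $\rot M=qs-pm$ for some $s\in\Z$. Let $D=\operatorname{diag}(e^L,e^{-L})$, lifted so that it fixes the multiples of $\pi/2$. Choose $B_0\in\widetilde G$ with $M=B_0D^qB_0^{-1}\z^{qs-pm}$, and define $B_j$ for $j\in\Z$ by the rules
\begin{equation}\label{rules}
B_{j+p}=C_jB_jD^{-1}\z^{-s},\qquad B_{j+q}=P^{-1}B_j\z^{-m}.
\end{equation}
The two rules commute. Starting from $B_0$, both $q$ uses of the first and $p$ uses of the second give $P^{-p}B_0\z^{-pm}$. So $B_j$ is well defined. The sequence $X_j=B_j^{-1}B_{j+1}$ is $q$-periodic, and $X_0\cdots X_{q-1}=B_0^{-1}P^{-1}B_0\z^{-m}$. Therefore
\begin{equation}\label{rotX}
\rot(X_0\cdots X_{q-1})=-m.
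\end{equation}

\noindent\textbf{Step 2: The matrices $X_j$.} By (\ref{rules}),
$$X_{j+p}=DB_j^{-1}C_j^{-1}C_{j+1}B_jX_jD^{-1}.$$
We have $C_j=C_{j+1}$ unless $j+p\equiv-1$. Writing $X=X_{-1}$, we obtain
$$X_{-1+rp}=D^rXD^{-r}\qquad(0\le r<q).$$
For $j=-1-p$ we have $X_j=D^{q-1}XD^{1-q}$ and $C_j^{-1}C_{j+1}=PA^{-1}P^{-1}A$. Hence $D^{-1}XDX_j^{-1}$ has trace $2+\lambda^2$, that is,
\begin{equation}\label{comm}
\tr(XD^qX^{-1}D^{-q})=2+\lambda^2.
\end{equation}
If $X$ covers $\left(\begin{smallmatrix}x&b\\c&y\end{smallmatrix}\right)$, the left side equals $2-4bc\sinh^2(qL)$. So $bc=-b_0c_0$ and $xy=1-b_0c_0$.

Suppose that $2\sinh(qL)\ge\lambda$, so that $xy\ge0$, and that $|m|\le q/2$. We use two operations. Multiplying all $X_j$ by the same power of $\z$ changes (\ref{rotX}) by a multiple of $q$. Conjugating them by a diagonal matrix in $GL(2,\R)$ changes at most its sign. In this way we arrange that $x,y\ge0$, that $c=c_0$, and that $X$ is lifted as in (\ref{lift}). Then $X=Y_0$, and comparison with (\ref{bc}) gives $X_{-1-j}=Y_j$ for all $j$. Thus $\rho(x,y)\equiv\pm m\pmod q$. Since $0\le\rho(x,y)\le q/2$, we get $\rho(x,y)=|m|$.

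\medskip\noindent\textbf{Step 3: A point with $x=y$.} We now work in $SL(2,\R)$, with $X$ as first defined. Write $-1=ip+i'q$. By (\ref{rules}), $X=\pm D^iB_0^{-1}M'B_0$, where $M'$ is a word in $A$ and $P$ that does not depend on $E$. By (\ref{comm}), the commutator of $M'$ and $M$ has trace $2+\lambda^2$. This is a polynomial identity in $E$, so it holds for every $E$. Consequently $M$ and $M'$ never share an eigenvector, and $M\ne\pm I$. In particular, all gaps of the periodic operator are open.

On $G$, choose continuous unit expanding and contracting eigenvectors $v^u,v^s$ of $M$ with $\det(v^u,v^s)>0$. By the monotonicity of the Weyl functions, they turn in opposite directions as $E$ increases. Their lines merge at both edges of $G$. So the angle from $v^u$ to $v^s$ tends to $0$ at one edge and to $\pi$ at the other. The diagonal entries of $B_0^{-1}M'B_0$ are
$$x'=\frac{\det(M'v^u,v^s)}{\det(v^u,v^s)},\qquad y'=\tr M'-x'.$$
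The function $\det(M'v^u,v^u)$ is continuous and has no zero on $\overline G$. Hence $x'\to+\infty$ at one edge and $x'\to-\infty$ at the other, and $y'$ does the opposite. Thus $e^{iL}x'=e^{-iL}y'$ at some $E\in G$. There $x=y$, and $xy\ge0$ gives $2\sinh(qL)\ge\lambda$.
\end{proof}

\subsection{Estimates of the Rotation Number}

Let $(x,y)$ be admissible with $x,y>0$, and write $\rho=\rho(x,y)$. Conjugation by the rotation through $\pi/2$ interchanges $x$ with $y$ and $b_j$ with $c_j$. So in the next two proofs we assume that $x\ge y$. Let $\varphi_0=0$ and $\varphi_{j+1}=Y_j(\varphi_j)$, so that $\varphi_{nq}/n\to\pi\rho$.

The first estimate is a variant of Lyapunov's classical inequality.

\begin{lemma}\label{crude}
We have $\rho\sqrt{xy}\le\Lambda$.
\end{lemma}

\begin{proof}
Assume $\rho>0$. For $i\ge1$, let $j_0$ be the last index with $\varphi_{j_0}\le i\pi$, and $j_1$ the first with $\varphi_{j_1}\ge i\pi+\pi/2$. By the strict form of (\ref{lift}), $\varphi_{j_0}>i\pi-\pi/2$ and $\varphi_{j_1}<(i+1)\pi$. So the ranges $J=[j_0,j_1)$ for different $i$ are disjoint.

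Follow the corresponding vector under the matrices $Y_j/x$, scaled so that its first coordinate is $1$ at time $j_0+1$. Its second coordinate is then at most $c_{j_0}/x$. Until time $j_1$ the first coordinate decreases, and the second grows by at most $c_j/x$ at step $j$. At time $j_1$ the first coordinate is nonpositive. Hence $x^2\le\sum_Jb_j\sum_Jc_j$, and so $\sum_J(b_j+c_j)\ge2x\ge2\sqrt{xy}$. In $n$ periods there are $\rho n+o(n)$ such ranges, while the sum of all $b_j+c_j$ is $2\Lambda n$.
\end{proof}

\begin{lemma}\label{averaging}
Let $\epsilon$ be less than a suitable absolute constant. Suppose that $\Lambda/q\le\epsilon$ and that every set $J$ of at most $q/\Lambda$ consecutive integers satisfies
\begin{equation}\label{disc}
\Big|\sum_{j\in J}\Big(b_j-\frac\Lambda q\Big)\Big|\le\epsilon,\qquad\Big|\sum_{j\in J}\Big(c_j-\frac\Lambda q\Big)\Big|\le\epsilon.
\end{equation}
Then $\pi\rho\le(1+C\epsilon)\Lambda$. If $x=y$, then also $\pi\rho\ge(1-C\epsilon)\Lambda$.
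\end{lemma}

\begin{proof}
We have $d_j:=b_j+c_j+\Lambda/q\le5\epsilon$. Write $x/y=e^{2\tau\Lambda/q}$ with $\tau\ge0$.

Suppose first that $\tau>10$. As long as the slope $s_j=\tan\varphi_j$ lies in $[0,1]$,
$$0<s_{j+1}=\frac{c_j+ys_j}{x-b_js_j}\le\frac yxs_j+2(b_j+c_j).$$
Over $n_0=\lceil q/(20\Lambda)\rceil$ consecutive indices, the sum of $b_j+c_j$ is at most $\frac18$. Also $(y/x)^{n_0}\le\frac12$. By induction, $s_j\le2\cdot\frac18\cdot2=\frac12$ for all $j$. So $\rho=0$.

Suppose now that $\tau\le10$. Since $xy=1-b_jc_j$, expanding $Y_j$ about the identity gives
$$\varphi_{j+1}-\varphi_j=c_j\cos^2\varphi_j+b_j\sin^2\varphi_j-\frac{\tau\Lambda}q\sin2\varphi_j+O(d_j^2).$$
For $g(\varphi)=\varphi-\frac\tau2\cos2\varphi$ we have $g'=1+\tau\sin2\varphi$, and therefore
\begin{align*}
g(\varphi_{j+1})-g(\varphi_j)={}&\frac\Lambda q\left(1-\tau^2\sin^22\varphi_j\right)+O(\epsilon d_j)\\
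&+\Big(b_j-\frac\Lambda q\Big)f_1(\varphi_j)+\Big(c_j-\frac\Lambda q\Big)f_2(\varphi_j),
\end{align*}
where $f_1,f_2$ and their derivatives are $O(1)$. Sum over a set $J$ of $\lfloor q/\Lambda\rfloor$ consecutive indices. There $\sum_Jd_j=O(1)$, so $\varphi_j$ has variation $O(1)$ on $J$. By (\ref{disc}) and summation by parts, the last three terms contribute $O(\epsilon)$. Hence $g(\varphi_j)$ increases over $J$ by at most $(1+O(\epsilon))\Lambda|J|/q$, with equality if $\tau=0$. As $g(\varphi)-\varphi$ is bounded, the lemma follows.
\end{proof}

\subsection{Passing to Irrational Frequencies}

\begin{proof}[Proof of Theorem \ref{heights}]
We take $p/q=p_n/q_n$ with $n$ large.

Let $E$ lie in the gap of $\sigma_{\lambda,\alpha}$ with label $m$, and put $\Lambda=\lambda/(2\sinh L(E))$. By (P1) and (P2), $E$ lies in a gap of the $n$th periodic operator, and $L_n(E)\to L(E)>0$. Write $N_n(E)\equiv m_np_n/q_n$ with $|m_n|\le q_n/2$. In Lemma \ref{product} we have $xy\to1$, so Lemma \ref{crude} gives $\limsup|m_n|\le\Lambda$. Since $N_n(E)\to\{m\alpha\}$ and $\alpha$ is irrational, $m_n=m$ for large $n$. Thus $|m|\le\Lambda$, which proves (1).

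Now assume (\ref{regular}), and note that it implies $\lambda\le\eta^2$. Consider the sequences (\ref{bc}) for any $L$ such that $|m|/2\le\Lambda\le4|m|$. We apply Proposition \ref{weighted} with $\theta=\pm p_n/q_n$, $Q=q_k$ and the weights $\lambda e^{-(2r+1)L}$. Full periods contribute nothing to (\ref{disc}), so the left sides of (\ref{disc}) are at most
$$2\Lambda/q_k+\lambda(q_k/\Lambda+2)\le12\eta.$$
So Lemma \ref{averaging} applies with $\epsilon=12\eta$ for large $n$.

For $E$ in the gap with label $m$, either $\Lambda\ge\pi|m|$, or $|m|\le\Lambda<\pi|m|$. In the second case Lemmas \ref{product} and \ref{averaging} give $\pi|m|\le(1+C\eta)\Lambda$ in the limit $n\to\infty$. This proves the upper bound in (2).

For the lower bound, define $L^0$ by $\lambda/(2\sinh L^0)=(1+C'\eta)\pi|m|$. Form the matrices $Y_j^0$ with parameters $\lambda,L^0$ and $x=y$, which is possible for large $n$. If the absolute constant $C'$ is large enough and $\eta_0$ is small enough, Lemma \ref{averaging} shows that their product has rotation number greater than $|m|$.

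Apply Lemma \ref{product} with coupling $\lambda'$. It gives an energy $E_n$ with $N_n(E_n)\equiv mp_n/q_n$ at which $\rho(x,x)=|m|$. We claim that $L_n(E_n)>L^0$. When $x=y$, we have the factorization
$$Y_j=\begin{pmatrix}1&0\\\gamma_j&1\end{pmatrix}\begin{pmatrix}1&-b_j\\0&1\end{pmatrix}\begin{pmatrix}1&0\\\gamma_j&1\end{pmatrix},\qquad\gamma_j=\frac{c_j}{1+x}.$$
It holds in $\widetilde G$ if the factors are lifted so as to have fixed points. Each factor, as a map of angles, is nondecreasing in its parameter. If $L_n(E_n)\le L^0$, then $b_j$ and $c_j$ are at least as large as for $Y_j^0$, and $x$ is no larger. Hence $Y_j\ge Y_j^0$ pointwise, and $\rho(x,x)>|m|$. This contradiction proves the claim.

By (P1), a limit point $E$ of $(E_n)$ satisfies $N(E)=\{m\alpha\}$ and $L(E)\ge L^0$ at coupling $\lambda'$. Since $\lambda\le\eta^2$, we have $L^0\ge(1-C\eta)\lambda/(2\pi|m|)$.
\end{proof}

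\section{Potential-Theoretic Tools and Setup}\label{sec:tools}

From now on $\HH$ is the upper half-plane, and $w=x+iy$ denotes a point of it. We apply the maximum principle only to functions that are bounded above. So $\infty$ and discrete sets of boundary points may be ignored.

\subsection{The Comb}

By the Thouless formula, $dN$ is the equilibrium measure of $\sigma_{\lambda,\alpha}$ and $L$ is its Green function. We use the classical comb representation \cite{MO,EY}. The function
$$\Theta_0(z)=1+\frac i\pi\int\log(z-E)\,dN(E)$$
maps $\HH$ conformally onto the half-strip $\{0<x<1,\ y>0\}$ with the vertical slits from $\{m\alpha\}$ to $\{m\alpha\}+ih_m/\pi$ removed. It extends continuously to $\R$, where it equals $N+iL/\pi$.

Let $[E_-,E_+]$ be the convex hull of the spectrum, and put
$$z(\zeta)=\tfrac12(E_++E_-)-\tfrac12(E_+-E_-)\cos\pi\zeta,\qquad\Theta(\zeta)=\Theta_0(z(\zeta))$$
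for $\zeta\in\HH$ with $0<\re\zeta<1$. By reflection in the vertical sides, $\Theta$ extends to a conformal map of $\HH$ onto a domain $\Omega$. This domain is $\HH$ minus one vertical slit over each point of $m\alpha+\Z$, for each $m\ne0$. We give that slit the label $m$. Its height is $h_m/\pi$ or $h_{-m}/\pi$, so it is at most $\lambda/(2\pi|m|)$.

The map $\Theta$ is continuous up to $\R$, and $\re\Theta$ is nondecreasing on $\R$. The function $\Theta(\zeta)-\zeta$ is bounded and $2$-periodic. By the maximum principle,
\begin{equation}\label{julia}
\im\Theta(\zeta)\ge\im\zeta.
\end{equation}
Let $\Sigma=\{t\in\R:\im\Theta(t)=0\}=\R\cap z^{-1}(\sigma_{\lambda,\alpha})$. On $\R$ the map $z$ is Lipschitz, and it is locally bi-Lipschitz off $\Z$. So $\dim_H\Sigma=\dim_H\sigma_{\lambda,\alpha}$.

\subsection{Harmonic Building Blocks}

Let $\mathcal P(w)=y/|w|^2$. Its integral over each horizontal line is $\pi$. If $w$ lies on the semicircle with diameter $[a-r,a+r]$, then
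\begin{equation}\label{semi}
\mathcal P(w-a+r)+\mathcal P(w-a-r)=1/y.
\end{equation}
Indeed, the distances from $w$ to the two endpoints have product $2ry$, and their squares have sum $4r^2$.

Let $g_h(w)$ be the harmonic measure of the slit $(0,ih]$ in $\HH\setminus(0,ih]$, extended by $1$ on the slit. The map $w\mapsto\sqrt{w^2+h^2}$ opens the slit onto $[-h,h]$. Hence $g_h\sim\frac{2h}\pi\mathcal P$ at infinity, and $\int_\R g_h(x+iy)\,dx=2h$ for $y>h$. Comparing $g_h$ with $h\mathcal P$, and with the harmonic measure of the imaginary axis in a quadrant, gives
\begin{equation}\label{gh}
g_h(w)\le\frac{hy}{x^2+y^2}\le\frac h{2|x|},\qquad g_h(w)\le\frac y{|x|}.
\end{equation}

\begin{lemma}\label{equi}
Let $|\theta-p/Q|\le Q^{-2}$ with $p,Q$ coprime, and let $\B$ be a set of $Q$ consecutive integers. Let $f\ge0$ be a function on $\HH$ that is harmonic for $y>1/Q$, with integral $\mu$ over each horizontal line there. Then, for all $w\in\HH$,
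$$\sum_{m\in\B}\sum_{l\in\Z}f(w\pm m\theta-l)\ge Q\mu\left(1-\frac2{Qy}\right).$$
\end{lemma}

\begin{proof}
We may assume that $y>2/Q$. Harnack's inequality gives $|\nabla f|\le2f/y$. So the periodization of $f(\cdot+iy)$ has mean $\mu$ and variation at most $2\mu/y$. Apply Proposition \ref{DK}.
\end{proof}

\subsection{Levels and Blocks}\label{levels}

Let $\lambda$ be smaller than a suitable absolute constant, and set
$$T=\log(1/\lambda),\qquad\eta=T^{-4},\qquad d=\lceil T\rceil,\qquad Q_k=q_{\max\{k-d,0\}}.$$
Since $q_{k+1}\ge2q_{k-1}$, we have $\ell_k+\ell_{k+1}\ge\log2$. Hence
\begin{equation}\label{count}
n-n'\le1+3(S_n-S_{n'})\qquad(n\ge n'\ge0).
\end{equation}

For $k\ge1$, \emph{level} $k$ is the interval $(\eta q_{k-1},\eta q_k]$. Each positive integer lies in exactly one level. For an interval $I=(u,v]$, write $|I|_{\log}=\log(v/u)$. The \emph{regular interval} of level $k$ is
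$$R_k=\big(\max\{\eta q_{k-1},\lambda q_k/\eta\},\ \eta q_k\big].$$
Condition (\ref{regular}) holds whenever $|m|\in R_k$, and
\begin{equation}\label{Rk}
(1-8\varepsilon_\lambda)\ell_k\le|R_k|_{\log}\le\ell_k.
\end{equation}
The rest of the level is empty unless $q_k/q_{k-1}>\eta^2/\lambda$, in which case $\ell_k\ge T/2$. It then consists of the \emph{core} $(q_{k-1},\lambda q_k]$, which may be empty, and at most two \emph{irregular intervals} $I$ with $|I|_{\log}\le8\log T$.

Cut the integers of each regular or irregular interval $I$ of level $k$ into consecutive \emph{blocks} $\B$ of $Q_k$ integers, starting from the left. The last block may extend beyond $I$. For $k>d$ we have $Q_k\le\lambda^{1/4}\eta q_{k-1}$. Comparison with $\int dm/m$ then gives
\begin{equation}\label{blocks}
\sum_{\B}\frac{Q_k}{\min\B}\le|I|_{\log}+\lambda^{1/4},\qquad\sum_{\B\subset I}\frac{Q_k}{\max\B}\ge|I|_{\log}-\lambda^{1/4}.
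\end{equation}
For $k\le d$ the first inequality holds with $1$ in place of $\lambda^{1/4}$.

Finally, let $j(y)$ be the least $j\ge0$ with $q_j\ge1/y$. This function is nonincreasing, and
\begin{equation}\label{jy}
j(y)\le j(r)+2+3\log(r/y)\qquad(0<y\le r).
\end{equation}

\section{Main Estimates}\label{sec:main}

In Subsections \ref{sub:lower} and \ref{sub:upper}, $\lambda$ is small and the notation of Subsection \ref{levels} is in force.

\subsection{The Lower Bound}\label{sub:lower}

\begin{proposition}\label{lower}
With $\delta=\frac2{\pi^2}(1+C\varepsilon_\lambda)\lambda$, we have
$$\dim_H\sigma_{\lambda,\alpha}\ge1-\delta\,\overline\kappa_\lambda(\alpha),\qquad\udim\sigma_{\lambda,\alpha}\ge1-\delta\,\underline\kappa_\lambda(\alpha).$$
\end{proposition}

We construct subharmonic functions that vanish on the slits and grow slowly towards the real axis. A Phragm\'en--Lindel\"of argument, of the type found in \cite{Da}, then shows that $\Sigma$ cannot be small.

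\begin{proof}
\noindent\textbf{Step 1: Obstacles.} For a block $\B$ of level $k$, put
$$h_\B=\frac{(1+C_0\eta)\lambda}{2\pi^2\min\B}\qquad\text{or}\qquad h_\B=\frac\lambda{2\pi\min\B},$$
according as $\B$ comes from a regular or an irregular interval. At each point $a\in\pm\B\alpha+\Z$, erect a vertical segment of height $h=h_\B$, and attach to it the function $g_h(w-a)+\eta h\mathcal P(w-a)$.

If the core of level $k$ is nonempty, also place a closed half-disc of radius $h=2\lambda/q_{k-1}$ at each point $a\in q_{k-1}^{-1}\Z$. Attach to it the function $2h[\mathcal P(w-a+h)+\mathcal P(w-a-h)]$.

We call these segments and half-discs the \emph{obstacles} of level $k$, and $h$ their \emph{size}. In all cases,
\begin{equation}\label{size}
\lambda/q_k\le h<1/q_{k-1}\le1/Q_k.
\end{equation}
The obstacles of level $k$ cover all slits of $\Omega$ with $|m|$ in level $k$. Outside the core this follows from Theorem \ref{heights}. If $|m|$ is in the core, the slit has height at most $\lambda/q_{k-1}$, and its foot is within $|m|/(q_{k-1}q_k)\le\lambda/q_{k-1}$ of $q_{k-1}^{-1}\Z$. So it lies in a half-disc.

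Let $F_k$ be the sum of the functions attached to the obstacles of level $k$, and let $\mu_k$ be its limit as $y\to\infty$. Then $F_k$ is $1$-periodic, continuous on $\HH$, and harmonic off the segments. By (\ref{semi}),
\begin{equation}\label{F1}
F_k\ge1+\eta h/y\quad\text{on each segment or semicircle of level $k$ and size $h$.}
\end{equation}
Apply Lemma \ref{equi} with $\theta=\alpha$ to each block, and with $\theta=p_{k-1}/q_{k-1}$ to the half-discs. This gives
\begin{equation}\label{F2}
F_k(w)\ge\mu_k\left(1-\frac2{Q_ky}\right)\qquad(w\in\HH).
\end{equation}
A block contributes $2Q_k(2+\pi\eta)h_\B$ to $\mu_k$, and the half-discs contribute $8\pi\lambda$. By (\ref{blocks}), the core and the irregular intervals together contribute $O(\lambda\log T)$. They occur only if $\ell_k\ge T/2$, so this is $O(\varepsilon_\lambda\lambda\ell_k)$. Using (\ref{count})--(\ref{blocks}) for the regular intervals, we obtain
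$$\gamma:=\sup_k(1+\eta)\mu_k\le C\lambda T,\qquad(1+\eta)\sum_{k=1}^n\mu_k\le\delta S_n+C.$$
Define $W_0=1$ and $W_k=W_{k-1}(1+(1+\eta)\mu_k)$. Then
\begin{equation}\label{W}
1\le W_k/W_{k-1}\le e^\gamma,\qquad W_n\le Ce^{\delta S_n}.
\end{equation}

\noindent\textbf{Step 2: The barrier.} For $n\ge1$, let
$$v_n=1+(1+\eta)\sum_{k=1}^nW_{k-1}(\mu_k-F_k).$$
Then $v_n\le W_n$, and $v_n\to1$ as $y\to\infty$. Fix $w$ and put $j=j(y)$. For $k=j+d+i$ with $i\ge1$, we have $Q_ky\ge2^{\lfloor i/2\rfloor}$. By (\ref{F2}) and (\ref{W}), the terms with $k>j+d$ add up to at most $C\gamma W_{j+d}$. Hence
\begin{equation}\label{vn}
v_n(w)\le(1+C\gamma)W_{j+d}-(1+\eta)\sum_{k\le\min\{n,j+d\}}W_{k-1}F_k(w).
\end{equation}
Since $\gamma d=O(\lambda T^2)$, it follows that $v_n(w)\le2W_{j(y)}$.

Now let $w$ lie on a segment or semicircle of level $k\le n$ and size $h$, so that $y\le h$. By (\ref{size}) and (\ref{jy}),
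$$k\le j\le k+2+3\log\frac h{\lambda y}.$$
Therefore
$$(1+C\gamma)\frac{W_{j+d}}{W_{k-1}}\le(1+C\lambda T^2)\left(\frac hy\right)^{3\gamma}\le(1+\eta)\left(1+\frac{\eta h}y\right).$$
Here we used $t^{3\gamma}\le1+3\gamma t$ and $\lambda T^2=o(\eta)$. By (\ref{F1}) and (\ref{vn}), $v_n(w)\le0$.

Let $u_n=0$ on the obstacles of level at most $n$, and $u_n=\max\{v_n,0\}$ elsewhere. This function is continuous and nonnegative on $\HH$, and harmonic where it is positive. So it is subharmonic. By (\ref{julia}), the bounded subharmonic function $U_n=u_n\circ\Theta$ satisfies
$$U_n(\zeta)\le2W_{j(\im\zeta)},\qquad U_n(\zeta)\to1\quad\text{as }\im\zeta\to\infty.$$
It tends to $0$ at each $t\in\R\setminus\Sigma$ for which $\Theta(t)$ lies on a slit with $|m|\le\eta q_n$.

\medskip\noindent\textbf{Step 3: Covers of $\Sigma$.} Put $\phi(r)=rW_{j(r)}$. We claim that every finite cover of $\Sigma\cap[0,2]$ by intervals $(t_i-r_i,t_i+r_i)$ satisfies
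\begin{equation}\label{content}
\sum_i\phi(r_i)\ge\frac1{4\pi}.
\end{equation}
Extend the cover $2$-periodically. On the rest of $\R$, the function $\im\Theta$ is bounded below by a positive number, so only finitely many labels occur there. Hence $U_n$ tends to $0$ there if $n$ is large.

On the semicircle over the $i$th interval, (\ref{jy}) and (\ref{W}) give $U_n(\zeta)\le4\phi(r_i)/\im\zeta$. By (\ref{semi}) and the maximum principle,
$$U_n(\zeta)\le4\sum_i\phi(r_i)\sum_{l\in2\Z}\big[\mathcal P(\zeta-t_i+r_i-l)+\mathcal P(\zeta-t_i-r_i-l)\big]$$
outside the half-discs over the intervals. Letting $\im\zeta\to\infty$ proves (\ref{content}).

We have $q_{j(r)-1}<1/r$ and $S_{j(r)}\le S_{j(r)-1}+T$. So (\ref{W}) gives $\phi(r)\le r^{1-\delta\overline\kappa_\lambda-o(1)}$ as $r\to0$. With (\ref{content}), this proves the bound on $\dim_H$.

For the box dimension, cover $0,1,2$ by three fixed intervals that contribute less than $1/(8\pi)$ to (\ref{content}). Near the rest of $\Sigma\cap[0,2]$, the map $z$ is locally bi-Lipschitz. So at least $1/(C_*\phi(r))$ intervals of length $r$ are needed to cover $\sigma_{\lambda,\alpha}$. For $r=1/q_n$ this number is at least $q_ne^{-\delta S_n}/C_*$. This proves the bound on $\udim$.
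\end{proof}

\subsection{The Upper Bound}\label{sub:upper}

\begin{proposition}\label{upper}
With $\delta=\frac2{\pi^2}(1-C\varepsilon_\lambda)\lambda$, we have for every $\lambda'\ge\lambda$
$$\ldim\sigma_{\lambda',\alpha}\le\frac1{1+\delta\,\overline\kappa_\lambda(\alpha)},\qquad\udim\sigma_{\lambda',\alpha}\le\frac1{1+\delta\,\underline\kappa_\lambda(\alpha)}.$$
\end{proposition}

\begin{proof}
Here $\Theta$, $\Omega$ and $L$ refer to the coupling $\lambda'$, while levels and blocks refer to $\lambda$. Let $n_0=0$, and let $n_i$ be the least $n$ with $S_n\ge S_{n_{i-1}}+T^3$. Put
$$\Delta_i=S_{n_i}-S_{n_{i-1}}\in[T^3,T^3+T],\qquad y_i=\lambda^2/q_{n_i}.$$

\noindent\textbf{Step 1: Selected slits.} Fix $i\ge1$. Select all blocks $\B\subset R_k$ with $n_{i-1}+11d<k\le n_i$, and put
$$h_\B=\frac{(1-(C_0+1)\eta)\lambda}{2\pi^2\max\B},\qquad F(w)=\sum_\B\ \sum_{a\in\pm\B\alpha+\Z}g_{h_\B}(w-a).$$
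By Theorem \ref{heights}(2), the slit of $\Omega$ over each such $a$ has height at least $y_i+h_\B$. So $F(w-iy_i)$ is harmonic on $\Omega\cap\{y>y_i\}$, and it vanishes on $\Omega\cap\{y=y_i\}$.

The omitted levels contribute at most $11dT=O(\Delta_i/T)$ to $\Delta_i$. By (\ref{count})--(\ref{blocks}), the limit of $F$ as $y\to\infty$ is therefore
$$\sum_\B4|\B|h_\B\ge\frac2{\pi^2}(1-C\varepsilon_\lambda)\lambda\Delta_i.$$
For the selected levels, $Q_k\ge2^{5d}q_{n_{i-1}}\ge\lambda^{-3}q_{n_{i-1}}$. Hence $Q_k(y_{i-1}-y_i)\ge1/(2\lambda)$, and Lemma \ref{equi} gives
\begin{equation}\label{Flow}
F(w-iy_i)\ge\frac2{\pi^2}(1-C\varepsilon_\lambda)\lambda\Delta_i\qquad(y\ge y_{i-1}).
\end{equation}

\noindent\textbf{Step 2: An upper bound for $F$.} We show that
\begin{equation}\label{Fup}
\sup F\le1+C/T.
\end{equation}
Consider two distinct selected feet $a,a'$, with labels $m,m'$ such that $|m'|\le|m|\in R_k$. If $m\ne m'$, then $0<|m-m'|<q_k$, so $|a-a'|\ge1/(2q_k)$ by (\ref{cf}). If $m=m'$, then $|a-a'|\ge1$. In both cases
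\begin{equation}\label{sep}
|a-a'|\ge\frac\lambda{2\eta\max\{|m|,|m'|\}}.
\end{equation}
By the maximum principle, it suffices to bound $F$ on one of the segments that define it. Let that segment have foot $a_0$ and label $m_0$, so that $y\le\lambda/|m_0|$ on it. Its own term equals $1$.

Group the other terms by the dyadic range $2^s\le|m|<2^{s+1}$ of their labels. Within a group, the heights are at most $b=\lambda2^{-s}$, and the feet are $b/(4\eta)$-separated. By (\ref{gh}) and (\ref{sep}), the nearest foot on each side of $a_0$ contributes at most $2\eta$. The remaining feet of the group contribute at most
$$2\sum_{l\ge1}\frac{by}{y^2+(lb/4\eta)^2}\le4\pi\eta.$$
Each $R_k$ meets at most $2+2\ell_k$ dyadic ranges. By (\ref{count}), there are $O(T^3)$ groups. As $\eta T^3=1/T$, this proves (\ref{Fup}).

\medskip\noindent\textbf{Step 3: Decay of the measure.} Fix $i_*\ge1$ and let $X=\{t\in\R:\im\Theta(t)\le y_{i_*}/2\}$. Let $\omega(\zeta)$ be the harmonic measure of $X$ in $\HH$, and put
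$$M_i=\sup\{\omega(\zeta):\im\Theta(\zeta)\ge y_i\}\le1.$$
For $1\le i\le i_*$, with $F$ as in Step 1, we claim that
$$\omega(\zeta)\le M_i\left(1-\frac{F(\Theta(\zeta)-iy_i)}{\sup F}\right)\qquad\text{on }\{\zeta\in\HH:\im\Theta(\zeta)>y_i\}.$$
Both sides are bounded and harmonic there, and the right side is nonnegative. At boundary points in $\HH$, the right side equals $M_i$. At real boundary points, $\omega$ tends to $0$. So the claim follows from the maximum principle.

By (\ref{Flow}) and (\ref{Fup}), $M_{i-1}\le e^{-\delta\Delta_i}M_i$. As $\im\zeta\to\infty$, $\omega(\zeta)$ tends to $|X\cap[0,1]|$, because $X$ is even and $2$-periodic. Hence
$$|X\cap[0,1]|\le M_0\le\exp(-\delta S_{n_{i_*}}).$$
The image of $X\cap[0,1]$ under the Lipschitz map $z$ is $\{E\in[E_-,E_+]:L(E)\le\pi y_{i_*}/2\}$, and it contains the spectrum. By Theorem \ref{heights}(1) and the concavity of $L$ on gaps, it has at most $C_*q_{n_{i_*}}$ components. The $\Delta_i$ are bounded. So for every $n$, the set $\sigma_{\lambda',\alpha}$ is covered by at most $C_*q_n$ intervals of total length at most $C_*e^{-\delta S_n}$.

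Put $r_n=e^{-\delta S_n}/q_n$. For $r\le r_n$, the spectrum is covered by $C_*e^{-\delta S_n}/r$ intervals of length $r$. Taking $r=r_n$ gives the bound on $\ldim$. For $r_{n+1}<r\le r_n$, we have
$$e^{-\delta S_n}\le C_*e^{-\delta S_{n+1}}\le r_{n+1}^{\vartheta-o(1)}\le r^{\vartheta-o(1)},\qquad\vartheta=\frac{\delta\underline\kappa_\lambda}{1+\delta\underline\kappa_\lambda}.$$
This gives the bound on $\udim$.
\end{proof}

\subsection{Badly Approximable Points}

In this subsection $\lambda>0$ is arbitrary. For $0<\epsilon<1$, let
$$\mathcal K_\epsilon=\left\{x\in[0,1]:\|x-m\alpha\|\ge\frac\epsilon{\max\{1,|m|\}}\ \text{for all }m\in\Z\right\}.$$
Bugeaud, Harrap, Kristensen and Velani \cite{BHKV} proved that, for every $\alpha$, the set of $x$ with $\inf_{m\ne0}|m|\,\|x-m\alpha\|>0$ has Hausdorff dimension one. Hence
\begin{equation}\label{bad}
\sup_\epsilon\dim_H\mathcal K_\epsilon=1.
\end{equation}
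For $x\in\mathcal K_\epsilon$, choose $t(x)\in[0,1]$ with $\re\Theta(t(x))=x$. There is no slit over $x$, so $t(x)\in\Sigma$. The points $t(x)$ stay away from $0$ and $1$.

\begin{proposition}\label{holder}
There is a $c=c(\lambda,\epsilon,\alpha)\in(0,1)$ such that, for all $x<x'$ in $\mathcal K_\epsilon$,
$$t(x')-t(x)\ge c^{\,j(x'-x)+1}(x'-x).$$
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\lambda$, $\epsilon$ and $\alpha$. The function $V=\im\Theta^{-1}$ is positive and harmonic on $\Omega$, and $V(w)-\im w$ is bounded. A slit with label $m$ has height less than $\lambda/|m|$, and its foot is at distance at least $\epsilon/|m|$ from $x$. So $\Omega$ contains the cone $|\re w-x|<(\epsilon/\lambda)\im w$. By Harnack's inequality, $V(x+i)\ge c$, and $V(x+iy)$ changes by a bounded factor when $y$ does.

Let $n\ge0$ and $|m|\le\epsilon q_{n+1}/2$. Write $m=m_0+lq_n$ with $|m_0|<q_n$ and $|l|\le|m|/q_n$. By (\ref{cf}), $\|lq_n\alpha\|\le\epsilon/(2q_n)$. Thus $\|x-m\alpha\|\ge R:=\epsilon/(2q_n)$. All other slits have height less than $Y:=2\lambda/(\epsilon q_{n+1})$. So $\Omega$ contains the disc of radius $R$ centered at $x+i(Y+R)$. Harnack's inequality in this disc gives
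$$V(x+iy)/y\ge c\,q_nV(x+i/q_n)\qquad(2Y\le y\le R).$$
By the preceding paragraph, this inequality extends to $1/q_{n+1}\le y\le1/q_n$ with a smaller $c$. It also holds there if $2Y>R$, since $q_{n+1}/q_n$ is then bounded. Induction on $n$ gives
\begin{equation}\label{V}
V(x+iy)\ge c^{\,j(y)+1}y\qquad(0<y\le1).
\end{equation}

Now put $y=x'-x$, and define
$$\psi(w)=\sin\frac{\pi(\re w-x)}y\,e^{-\pi\im w/y}\quad\text{if }x<\re w<x',\qquad\psi(w)=0\quad\text{otherwise}.$$
Then $\psi\circ\Theta$ is subharmonic and at most $1$. It vanishes on $\R$ outside $(t(x),t(x'))$. So it is at most the harmonic measure of that interval, which yields
$$\psi(w)\le\frac{t(x')-t(x)}{\pi V(w)}\qquad(w\in\Omega).$$
Take $w=x+sy+iy$ with $s=\min\{\frac12,\frac\epsilon{2\lambda}\}$. Then $\psi(w)=e^{-\pi}\sin\pi s$, and $V(w)\ge cV(x+iy)$. The proposition follows from (\ref{V}).
\end{proof}

\section{Concluding the Proofs}\label{sec:end}

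\begin{proof}[Proof of Theorem \ref{main}]
Combine Proposition \ref{lower}, Proposition \ref{upper} with $\lambda'=\lambda$, and the inequality $\dim_H\le\ldim$. For $\kappa\in[0,1]$ and $\delta=O(\lambda)$ we have $1-(1+\delta\kappa)^{-1}=\delta\kappa(1+O(\lambda))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We always have $\overline\kappa_\lambda\le1$. If $\alpha$ is of bounded type and $1/\lambda\ge1+\max a_k$, then $\underline\kappa_\lambda=\overline\kappa_\lambda=1$. This gives (1) and the first half of (2).

Both $\overline\kappa_\lambda$ and $\underline\kappa_\lambda$ are nondecreasing as $\lambda$ decreases. This gives (3). Finally,
$$\log q_n-S_n\le\sum_{k=1}^n\log^+(\lambda(a_k+1)).$$
By the ergodic theorem for the Gauss map, for almost every $\alpha$ and all $\lambda\in\{\frac12,\frac13,\dots\}$, the right side divided by $n$ has a limit that is $O(\lambda)$. Since $\log q_n\ge\lfloor n/2\rfloor\log2$, monotonicity gives $\underline\kappa_\lambda\to1$ for almost every $\alpha$.
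\end{proof}

\begin{proof}[Proof of Theorem \ref{allcoupling}]
We have $a_1\cdots a_n\le q_n\le2^na_1\cdots a_n$. So the two conditions in the theorem say that $\frac1n\log q_n$ has infinite lower limit and infinite upper limit, respectively.

Fix a small $\lambda_1\le\lambda$. By (\ref{count}), $\overline\kappa_{\lambda_1}>0$ if the first condition fails, and $\underline\kappa_{\lambda_1}>0$ if the second fails. Proposition \ref{upper} then shows that the corresponding dimension of $\sigma_{\lambda,\alpha}$ is less than one.

By Proposition \ref{holder} and (\ref{jy}), the map $t(x)\mapsto x$ is H\"older continuous from a subset of $\Sigma$ onto $\mathcal K_\epsilon$. By (\ref{bad}), $\dim_H\sigma_{\lambda,\alpha}>0$. If $\frac1n\log q_n\to\infty$, then $j(y)=o(\log(1/y))$, so every H\"older exponent less than one is allowed. Thus $\dim_H\sigma_{\lambda,\alpha}\ge\dim_H\mathcal K_\epsilon$ for all $\epsilon$, and the dimension equals one.

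Suppose that $\frac1n\log q_n\to\infty$ along a subsequence. The set $\mathcal K_\epsilon$ contains a $1/q_n$-separated subset with at least $q_n^{\dim_H\mathcal K_\epsilon-o(1)}$ points. By Proposition \ref{holder}, its image under $z\circ t$ is a $q_n^{-1-o(1)}$-separated subset of $\sigma_{\lambda,\alpha}$ along the subsequence. By (\ref{bad}), $\udim\sigma_{\lambda,\alpha}=1$.
\end{proof}

\begin{remark}
Large partial quotients enter the proof of Theorem \ref{main} through the cores. When $q_k/q_{k-1}>1/\lambda$, the slits with $q_{k-1}<|m|\le\lambda q_k$ cluster in half-discs of total width $O(\lambda)$ per period, however many such slits there are. This is why $\ell_k$ is truncated at $\log(1/\lambda)$. We do not claim that the error term $O(\varepsilon_\lambda)$ is optimal.
\end{remark}

\appendix

\section{Continued Fractions and Equidistribution}

We use the standard facts that $q_{k+1}\ge2q_{k-1}$, that $|p_n/q_n-p_k/q_k|\le q_k^{-2}$ for $n>k$, and that
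\begin{equation}\label{cf}
|q_k\alpha-p_k|<\frac1{q_{k+1}},\qquad\|m\alpha\|\ge\frac1{2q_k}\quad(0<|m|<q_k).
\end{equation}
In the two propositions below, $\theta$ is a real number with $|\theta-p/Q|\le Q^{-2}$ and $p,Q$ coprime. The first is the Denjoy--Koksma inequality.

\begin{propsec}\label{DK}
If $f$ has bounded variation on $\R/\Z$, then for every $x$,
$$\Big|\sum_{r=0}^{Q-1}f(x+r\theta)-Q\int f\Big|\le\operatorname{Var}f.$$
\end{propsec}

\begin{proof}
The points $x+i/Q$ cut the circle into $Q$ arcs. With a suitable choice of endpoints, each half-open arc contains exactly one of the points $x+r\theta$. Compare $f$ at that point with its mean over the arc.
\end{proof}

\begin{propsec}\label{weighted}
Let $w_0\ge w_1\ge\dots\ge0$ have sum $\Lambda$, and let $I\subset\R/\Z$ be an arc with $|I|\le1/\Lambda$. Then for every $x$,
$$\Big|\sum_{r\ge0}w_r\chi_I(x+r\theta)-\Lambda|I|\Big|\le\frac{2\Lambda}Q+w_0\Big(\frac Q\Lambda+2\Big).$$
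\end{propsec}

\begin{proof}
Let $D_R=\sum_{r<R}(\chi_I(x+r\theta)-|I|)$. By Proposition \ref{DK}, each group of $Q$ consecutive terms contributes at most $2$ in absolute value, and an incomplete group contributes at most $Q|I|+2$. So $|D_R|\le2R/Q+Q/\Lambda+2$. The quantity to be estimated equals $\sum_{R\ge1}(w_{R-1}-w_R)D_R$. Now use $\sum(w_{R-1}-w_R)R=\Lambda$ and $\sum(w_{R-1}-w_R)=w_0$.
\end{proof}

\end{document}
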